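\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\renewcommand\P{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\St{\operatorname{St}}
\newcommand\vol{\operatorname{vol}}
\newcommand\tp{\operatorname{top}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fp{\mathfrak{p}}

\begin{document}

\title[The $k$-plane maximal conjecture over finite fields]{The $k$-plane maximal conjecture and sharp Kakeya estimates for algebraic varieties over finite fields}
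\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $k$-plane maximal conjecture of Ellenberg, Oberlin and Tao: for every finite field $F$ and every $f:F^n\to\R$,
$$
\Big\| \sup_{a\in F^n}\sum_{v\in\pi+a}|f(v)| \Big\|_{\ell^n(\Gr(F^n,k))}\le C_k\,|\Gr(F^n,k)|^{1/n}\,\|f\|_{\ell^{n/k}(F^n)},
$$
with $C_k$ independent of both $F$ and $n$. More generally, we extend their Kakeya maximal theorem for curves meeting a variety $W$ to varieties of dimension $k$ and arbitrary degree. For curves we obtain the asymptotically optimal constant.
\end{abstract}

\maketitle

\section{Introduction}

Building on Dvir's solution \cite{dvir} of the finite field Kakeya problem, Ellenberg, Oberlin and Tao \cite[Theorem 1.6]{eot} proved the following estimate.

\begin{theorem}[Kakeya maximal estimate for curves]\label{eot-thm}
Let $F$ be a field with $q$ elements, and let $W\subset\P^N$ be a variety of dimension $n-1$ and degree at most $d$. Every $f:\P^N(F)\to\R$ satisfies
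$$
\Big\|\sup_{\gamma\ni w}\sum_{v\in\gamma(F)}|f(v)|\Big\|_{\ell^n(W(F))}\le C_{N,d,n}\,q^{(n-1)/n}\|f\|_{\ell^n},
$$
where $\gamma$ runs over the irreducible curves through $w$ that have degree at most $d$ and do not lie in $W$.
\end{theorem}

\begin{remark}\label{const-rem}
For lines in $F^n$, with $W$ the hyperplane at infinity, Dhar \cite{dhar} bounded the mean $n$th power of the maximal function by $(2-1/q)^n\|f\|_{\ell^n}^n$. He also remarked that the argument of Bukh and Chao \cite{bc} for Kakeya sets can be used to remove the remaining factor of $2$ in that case.
\end{remark}

Our main aim is to replace curves by varieties of higher dimension. The basic example is the operator
$$
T_{n,k}f(\pi):=\sup_{a\in F^n}\sum_{v\in\pi+a}|f(v)|,
$$
where $\pi$ lies in the Grassmannian $\Gr(F^n,k)$ of $k$-dimensional subspaces of $F^n$. The optimal estimates for $T_{n,k}$ were predicted in \cite[Conjecture 4.13]{eot}. We prove the endpoint estimate, from which the rest of the conjecture follows (see \S\ref{range-sec}). Throughout the paper,
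$$C_k:=(12k^4)^k.$$

\begin{theorem}[$k$-plane maximal conjecture for $F^n$]\label{plane-thm}
If $1\le k<n$, then every $f:F^n\to\R$ satisfies
$$
\|T_{n,k}f\|_{\ell^n(\Gr(F^n,k))}\le C_k\,|\Gr(F^n,k)|^{1/n}\,\|f\|_{\ell^{n/k}}.
$$
\end{theorem}

\begin{remark}
Bueti \cite{bueti} obtained estimates for a smaller range of exponents. The mixed-norm estimate in \cite[\S4]{eot} gives an inequality of the above form with the exponent $n$ on the Grassmannian lowered to $n-k+1$. Ellenberg and Erman \cite{ee} and Dhar, Dvir and Lund \cite{ddl} bounded the size of a set with a rich $k$-plane in every direction; sets with rich planes in a fraction of the directions are studied in \cite{dd}, \cite{lz}. Koh and Kwak \cite{kk} proved the sharp estimates for the $k$-plane transform, in which there is no supremum. We know of no earlier proof of the conjecture for general $k$.
\end{remark}

Theorems \ref{eot-thm} and \ref{plane-thm} have a common generalization. Let $W\subset\P^N$ be an algebraic set of pure dimension $n-1$, and let $\Gr(W,k)$ be the set of projective $(k-1)$-planes defined over $F$ and contained in $W$. Thus $\Gr(W,1)=W(F)$. An irreducible projective variety $\gamma$ of dimension $k$ is \emph{attached} to $\pi\in\Gr(W,k)$ if
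\begin{itemize}
\item $k=1$ and $\gamma$ passes through the point $\pi$; or
\item $k\ge2$ and $\pi$ is the set-theoretic intersection of $\gamma$ with some hypersurface.
\end{itemize}
For instance, every $k$-plane containing $\pi$ is attached to $\pi$. Put
$$
T_{W,k}f(\pi):=\sup_{\gamma\text{ attached to }\pi}\ \frac1{\deg\gamma}\sum_{v\in\gamma(F)\setminus W}|f(v)|.
$$
No bound is imposed on the degree of $\gamma$.

\begin{theorem}[Kakeya maximal estimate for $k$-dimensional varieties]\label{gen-thm}
Let $1\le k<n$, and let $W\subset\P^N$ have pure dimension $n-1$ and degree $d$. If $q\ge d$, then every $f:\P^N(F)\to\R$ satisfies
$$
\|T_{W,k}f\|_{\ell^n(\Gr(W,k))}\le C_k\,d^{(k+1)/n}\,|\Gr(F^n,k)|^{1/n}\,\|f\|_{\ell^{n/k}}.
$$
If $q<d$, the same holds with an additional factor $2d^k$.
\end{theorem}

\begin{remark}
For $k\ge2$ it would not be enough to ask that $\gamma$ contain $\pi$. Let $W$ be a hyperplane in $\P^n$ with $n\ge3$, and let $f$ be the indicator of a rational line $\ell\not\subset W$. Each line $\pi\subset W$ lies together with $\ell$ on a plane or an irreducible quadric surface. The maximal function would then be at least $q/2$ everywhere, although $\|f\|_{\ell^{n/2}}=(q+1)^{2/n}$.
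\end{remark}

We do not claim that the dependence on $k$ and $d$ in Theorem \ref{gen-thm} is optimal. For curves, however, we can find the best constant.

\begin{theorem}[Sharp Kakeya maximal estimate for curves]\label{curve-thm}
Let $n\ge2$, and let $W\subset\P^N$ have pure dimension $n-1$ and degree $d$. For every $q$ and every $f:\P^N(F)\to\R$,
\begin{equation}\label{sharp}
\sum_{w\in W(F)}T_{W,1}f(w)^n\le 2^{n-1}d\,(q+1)^{n-1}\sum_{v\in\P^N(F)}|f(v)|^n.
\end{equation}
For each $n$ and $d$, the factor $2^{n-1}d$ cannot be replaced by a smaller number independent of $q$ and $W$.
\end{theorem}

\begin{remark}
It follows that Theorem \ref{eot-thm} holds with $C_{N,d,n}=5d^2$. Indeed, by \eqref{sharp} the points off $W$ contribute at most $3d^2$ to the constant. The points on $W$ contribute at most $\frac32d^2$, by H\"older's inequality and the bounds $|\gamma\cap W|\le d^2$ and $|W(F)|\le d(q+1)^{n-1}$ from \cite[Appendix A]{eot}. The case $n=1$ is trivial.
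\end{remark}

Applying Theorem \ref{plane-thm} to an indicator function gives a bound for Furstenberg sets.

\begin{corollary}[Furstenberg sets with few directions]\label{set-cor}
Suppose that at least $\delta|\Gr(F^n,k)|$ subspaces of dimension $k$ have a translate containing at least $m$ points of $E\subset F^n$. Then
$$|E|\ge(12k^4)^{-n}\,\delta^{1/k}m^{n/k}.$$
\end{corollary}

The exponent $1/k$ is optimal: if $E$ is a subspace of dimension $j\ge k$ and $m=q^k$, then $\delta$ is comparable to $q^{-k(n-j)}$. When $\delta=1$, a better constant is known \cite{ddl}.

Theorem \ref{plane-thm} is proved in Section \ref{flat-sec}, and Theorems \ref{gen-thm} and \ref{curve-thm} in Section \ref{gen-sec}. We impose vanishing with weighted multiplicities, as in \cite{dkss}, \cite{eot}, and pass to ideals of top-degree forms, as Ellenberg and Erman do in \cite{ee}. We then count dimensions one degree at a time, in the spirit of \cite{dhar}, \cite{dd}. The count takes place on $k$-tuples of vectors, since such a tuple usually determines a $k$-plane. This is the principle behind the Blaschke--Petkantschin formula and Drury's work \cite{drury} on the $k$-plane transform.

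The new step is to give each of the $k$ vectors \emph{its own multiplicity and its own grading}. Roughly speaking, the restriction of $f$ to a $k$-plane has $k$ different scales, and the $i$th multiplicity is chosen to cancel the $i$th scale. After this normalization, the rational planes can be separated from one another by polynomials. The gradings then allow us to sum over all scales without a logarithmic loss. Section \ref{var-sec} contains two further consequences.

\subsection{Notation}
We write $K$ for the algebraic closure of $F$, and put $\kappa:=q+1$. Polynomials, varieties and dimensions are over $K$, and $X(F):=X\cap\P^N(F)$ for $X\subset\P^N$. A polynomial \emph{vanishes to order $a$} at a point with maximal ideal $\fm$ if it lies in $\fm^{\lceil a\rceil}$; this is no condition when $a\le0$. The Hasse derivatives are defined by $P(x+y)=\sum_\beta\partial^\beta P(x)y^\beta$, and $\partial^\beta$ lowers orders of vanishing by at most $|\beta|$. We use $\E$ for the average over a finite set and $\mu$ for Lebesgue measure. The letter $M$ always denotes one of $1,2,4,8,\ldots$. In limits as $M\to\infty$, everything else, including $F$ and $f$, is fixed.

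\section{The flat case}\label{flat-sec}

We shall deduce Theorem \ref{plane-thm} from an inequality for sequences of ideals, which will be used again in the next section.

\begin{definition}[Systems]
A \emph{system} $I$ in a polynomial ring $R$ in $m$ variables is a sequence of homogeneous ideals $I(M)$ of finite codimension such that $I(M)^2\subset I(2M)$. Its \emph{volume} is
$$\vol(I):=\lim_{M\to\infty}\frac{m!}{M^m}\dim R/I(M).$$
\end{definition}

The limit exists by the following standard construction (compare \cite{mustata}). Fix a monomial order. For an ideal $J$, let $\St(J)$ be the set of exponents of the monomials that are not leading monomials of elements of $J$. These monomials form a basis of $R/J$. The bounded sets
$$D_M:=\{\xi\in[0,\infty)^m:\lfloor M\xi\rfloor\in\St(I(M))\}$$
decrease as $M$ doubles, because $I(M)^2\subset I(2M)$ and $\lfloor2M\xi\rfloor\ge2\lfloor M\xi\rfloor$ in each coordinate. Call their intersection $D(I)$. If $B\subset\R^m$ is convex, its boundary is null, and dominated convergence gives
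\begin{equation}\label{shape}
\frac{|\St(I(M))\cap MB|}{M^m}=\int_{D_M}1_B\Big(\frac{\lfloor M\xi\rfloor}{M}\Big)\,d\xi\longrightarrow\mu(D(I)\cap B).
\end{equation}
In particular $\vol(I)=m!\,\mu(D(I))$.

Put $r:=n-k$, and take variables $x=(x_1,\ldots,x_r)$ and $u=(u_1,\ldots,u_k)$. A matrix $Y\in F^{r\times k}$ determines the subspace $\pi_Y:=\{x=Yu\}$.

\begin{proposition}[Volume inequality]\label{vol-prop}
Let $I$ be a system in $K[x,u]$, and let $J_Y$ be a system in $K[u]$ for each $Y\in F^{r\times k}$. Suppose that there is an integer $c\ge0$ such that
\begin{equation}\label{hyp}
u_j^{\kappa|\beta|+c}\,(\partial_x^\beta P)(Yu,u)\in J_Y(M)
\end{equation}
for all $M,Y,j,\beta$ and all $P\in I(M)$. Then
$$\E_Y\vol(J_Y)^n\le C_k^n\vol(I)^k.$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{plane-thm} assuming Proposition \ref{vol-prop}]
Put $g:=|f|^{1/k}$, and choose linear coordinates $(x,u)$ on $F^n$. Let $\fa(M)\subset K[x,u]$ be the ideal of polynomials vanishing to order $Mg(v)$ at each $v\in F^n$. Let $I(M)$ be spanned by the top-degree forms of the elements of $\fa(M)$. The two ideals have the same codimension, which by the Chinese remainder theorem is $\sum_v\binom{\lceil Mg(v)\rceil+n-1}{n}$. Hence $I$ is a system with
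$$\vol(I)=\sum_v|f(v)|^{n/k}.$$

For each $Y$, choose a plane $\{x=Yu+b_Y\}$ attaining $T_{n,k}f(\pi_Y)$. Apply the same construction to the weight $u\mapsto g(Yu+b_Y,u)$ on $F^k$. This gives ideals $\fb_Y(M)\subset K[u]$ and a system $J_Y$ with
$$\vol(J_Y)=T_{n,k}f(\pi_Y).$$

A nonzero form $P\in I(M)$ of degree $t$ is the top-degree form of some $Q\in\fa(M)$. As $u_j^q-u_j$ vanishes on $F^k$, we have
$$(u_j^q-u_j)^{|\beta|}\,(\partial_x^\beta Q)(Yu+b_Y,u)\in\fb_Y(M).$$
This polynomial has degree at most $t+(q-1)|\beta|$, and its part of that degree is $u_j^{q|\beta|}(\partial_x^\beta P)(Yu,u)$. So \eqref{hyp} holds with $c=0$, and
$$\E_Y\,T_{n,k}f(\pi_Y)^n\le C_k^n\|f\|_{\ell^{n/k}}^n.$$
Now average over all choices of coordinates, which makes $\pi_Y$ uniformly distributed in $\Gr(F^n,k)$.
\end{proof}

We turn to Proposition \ref{vol-prop}. For $1\le i\le k$, let $\sigma_i$ denote the total degree of a monomial in the variables $x_1,\ldots,x_r,u_1,\ldots,u_i$. We also regard $\sigma_i$ as a linear function of the exponent. Order the monomials of $K[x,u]$ by comparing $(\sigma_k,\sigma_{k-1},\ldots,\sigma_1)$ lexicographically, breaking ties by any fixed monomial order. On $K[u]$ we have $\sigma_i(\xi)=\xi_1+\cdots+\xi_i$, and the induced order is the graded reverse lexicographic order. From now on $\St$ and $D$ refer to these orders. Define the cone
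$$\mathcal C:=\{\xi\in[0,\infty)^k:\ i\xi_i\ge\sigma_i(\xi)\text{ for }1\le i\le k\}.$$
The next lemma lets us work inside this cone.

\begin{lemma}[Reordering the variables]\label{cone-lem}
Let $J\subset K[u]$ be a homogeneous ideal, and let $\rho$ run over the $k!$ permutations of the variables. For every $t\ge0$,
$$\dim(K[u]/J)_t\le\sum_\rho|\{\alpha\in\St(\rho J)\cap\mathcal C:|\alpha|=t\}|.$$
\end{lemma}

\begin{proof}
We induct on $k$, the case $k=1$ being clear. Put $A:=K[u]/J$. Each monomial of degree $t$ is divisible by some $u_j^{\lceil t/k\rceil}$, so
$$\dim A_t\le\sum_{j=1}^k\dim(u_j^{\lceil t/k\rceil}A)_t.$$
By symmetry, it suffices to bound the term $j=k$ by the contribution of the permutations fixing $u_k$.

Write $u'=(u_1,\ldots,u_{k-1})$ and $J_a:=\{P(u',0):u_k^aP\in J\}$. Multiplication by $u_k^a$ identifies $K[u']/J_a$ with $u_k^aA/u_k^{a+1}A$. Therefore
$$\dim(u_k^{\lceil t/k\rceil}A)_t=\sum_{t/k\le a\le t}\dim(K[u']/J_a)_{t-a}.$$
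In our order, a form is divisible by $u_k^a$ as soon as its leading monomial is. It follows that $(\alpha',a)\in\St(J)$ if and only if $\alpha'\in\St(J_a)$, and the same holds after permuting $u'$. Apply the inductive hypothesis to each $J_a$. The condition $a\ge t/k$ is the last of the inequalities defining $\mathcal C$, so the claim follows.
\end{proof}

The main step is an estimate in which each $\sigma_i$ is confined to a dyadic interval.

\begin{proposition}[Dyadic estimate]\label{dyadic}
Assume the hypotheses of Proposition \ref{vol-prop}, and put $D_Y:=D(J_Y)\cap\mathcal C$. For all $\tau_1,\ldots,\tau_k\in2^{\Z}$,
\begin{multline*}
\sum_Y\prod_{i=1}^k\tau_i^r\,\mu\big(D_Y\cap\{\tau_i\le\sigma_i<2\tau_i\}\big)\\
\le(kr)!\,(2k\kappa)^{kr}\prod_{i=1}^k\mu\big(D(I)\cap\{\tau_i/2\le\sigma_i<2\tau_i\}\big).
\end{multline*}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{vol-prop} assuming Proposition \ref{dyadic}]
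Sum over $\tau_1,\ldots,\tau_k$. On the left we have $\tau_i>\xi_i/2$ throughout the $i$th set. On the right, each point of $D(I)$ is counted at most twice in each factor. Thus
\begin{equation}\label{moments}
\sum_Y\prod_{i=1}^k\int_{D_Y}\xi_i^r\,d\xi\le(kr)!\,(4k\kappa)^{kr}\Big(\frac{2\vol(I)}{n!}\Big)^k.
\end{equation}
Suppose that $V:=\mu(D_Y)>0$, and put $m_i:=\int_{D_Y}\xi_i^r\,d\xi$. By Markov's inequality, at least half of $D_Y$ lies in the box where $0\le\xi_i\le(2km_i/V)^{1/r}$ for all $i$. Comparing measures gives
$$V^n\le2^r(2k)^km_1\cdots m_k.$$
Insert this into \eqref{moments}, and use $(kr)!\le k^{kr}(r!)^k$, $r!/n!\le1/k$ and $\kappa\le3q/2$. We obtain
\begin{equation}\label{conebound}
\E_Y\,\mu(D_Y)^n\le2^r4^k(6k^2)^{kr}\vol(I)^k\le(12k^2)^{kn}\vol(I)^k.
\end{equation}

Hypothesis \eqref{hyp} is preserved if we permute the variables $u_j$ together with the columns of $Y$. So \eqref{conebound} also holds with $D(\rho J_Y)\cap\mathcal C$ in place of $D_Y$. By Lemma \ref{cone-lem} and \eqref{shape},
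$$\vol(J_Y)\le k!\sum_\rho\mu(D(\rho J_Y)\cap\mathcal C).$$
Minkowski's inequality now gives the result, since $(k!)^2(12k^2)^k\le C_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dyadic}]
Enlarge $c$ so that Lemma \ref{interp} holds with this constant in $\P^{kr}$. Let $L$ be a large power of two, and set
$$M_i:=\frac L{\tau_i},\qquad s:=\Big\lfloor\frac{L/(2k)-c}{\kappa}\Big\rfloor,\qquad a:=\kappa s+c\le\frac L{2k}.$$
We shall construct a linear map and estimate its rank in two ways.

\emph{Step 1: one degeneration for each $i$.}
Give monomials the multidegree $(\sigma_k,\ldots,\sigma_i)$. For $P\ne0$, let $\tp_iP$ be the sum of the terms of $P$ of lexicographically largest multidegree. Let $I_i$ and $J_{Y,i}$ be the spans of the $\tp_iP$, with $P$ in $I(M_i)$ and in $J_Y(M_i)$ respectively. These are multigraded ideals, and each of their nonzero multihomogeneous elements is itself such a $\tp_iP$. Since $P$ and $\tp_iP$ have the same leading monomial,
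\begin{equation}\label{same}
\St(I_i)=\St(I(M_i)),\qquad\St(J_{Y,i})=\St(J_Y(M_i)).
\end{equation}
Write $u_{\le i}$ for the column vector $(u_1,\ldots,u_i,0,\ldots,0)$. We claim that
\begin{equation}\label{hypi}
u_i^a\,(\partial_x^\beta P)(Yu_{\le i},u)\in J_{Y,i}\qquad(P\in I_i,\ |\beta|<s).
\end{equation}
We may suppose that $P=\tp_iQ$ with $Q\in I(M_i)$. By \eqref{hyp}, the polynomial $u_i^a(\partial_x^\beta Q)(Yu,u)$ lies in $J_Y(M_i)$. The variables $x_1,\ldots,x_r,u_1,\ldots,u_i$ all have multidegree $(1,\ldots,1)$, and $u_{i+1},\ldots,u_k$ have smaller multidegree. Hence the expression in \eqref{hypi} is either zero or $\tp_i$ of this polynomial, which proves the claim.

\emph{Step 2: the linear map.}
Take $k$ sets of variables $(x^{(i)},u^{(i)})$. Let $\mathcal R$ be the polynomial ring in all of them, and $\mathcal U$ the polynomial ring in the $u^{(i)}$. Let $\mathcal I\subset\mathcal R$ and $\mathcal J_Y\subset\mathcal U$ be the ideals generated by the $I_i$ and by the $J_{Y,i}$, each written in the $i$th set of variables. Thus
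$$\mathcal R/\mathcal I=\bigotimes_{i=1}^kK[x,u]/I_i,\qquad\mathcal U/\mathcal J_Y=\bigotimes_{i=1}^kK[u]/J_{Y,i}.$$
Let $X$ be the $r\times k$ matrix with columns $x^{(i)}$. Let $U$ be the triangular $k\times k$ matrix with columns $u^{(i)}_{\le i}$, and put
$$\Delta:=\det U=u_1^{(1)}u_2^{(2)}\cdots u_k^{(k)}.$$
Let $Z$ be an $r\times k$ matrix of new variables, and let $\fm_Y\subset K[Z]$ be the ideal of the point $Y$. The substitution $X=ZU$ defines a $\mathcal U$-algebra homomorphism $\phi:\mathcal R\to\mathcal U[Z]$. Define
$$\Lambda:\mathcal R\to\bigoplus_Y(\mathcal U/\mathcal J_Y)\otimes(K[Z]/\fm_Y^s)$$
by sending $P$ to the class of $\Delta^a\phi(P)$ in each summand.

The kernel of $\Lambda$ is an ideal, and it contains $\mathcal I$. Indeed, for $P\in I_i$ written in the $i$th set of variables, Taylor's formula gives
$$\phi(P)=\sum_\beta(\partial_x^\beta P)\big(Yu^{(i)}_{\le i},u^{(i)}\big)\,\big((Z-Y)u^{(i)}_{\le i}\big)^\beta.$$
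The terms with $|\beta|\ge s$ vanish modulo $\fm_Y^s$. By \eqref{hypi}, the others vanish modulo $\mathcal J_Y$ after multiplication by $\Delta^a$.

Grade $\mathcal R$ by $\Z^k$, the $i$th degree being $\sigma_i$ in the $i$th set of variables. Let $\mathcal R'$ be spanned by the monomials whose $k$ degrees all lie in $[L/2,2L)$. Since $I_i$ is homogeneous for $\sigma_i$, we deduce from \eqref{same} that
\begin{equation}\label{upper}
\dim\Lambda(\mathcal R')\le\prod_{i=1}^k\big|\St(I(M_i))\cap\{L/2\le\sigma_i<2L\}\big|.
\end{equation}

\emph{Step 3: separating the planes.}
By Cramer's rule, each entry of $X\operatorname{adj}U$ is the determinant of $U$ with one row replaced by a row of $X$. These entries therefore have degree $(1,\ldots,1)$, as does $\Delta$. Moreover $\phi(X\operatorname{adj}U)=\Delta Z$. So if $h\in K[Z]$ has degree at most $a$, with homogeneous parts $h_l$, then
$$\tilde h:=\sum_{l=0}^a\Delta^{a-l}h_l(X\operatorname{adj}U)$$
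is homogeneous of degree $(a,\ldots,a)$ and satisfies $\phi(\tilde h)=\Delta^ah$.

Put
$$\Gamma_{Y,i}:=\St(J_Y(M_i))\cap\mathcal C\cap\{L\le\sigma_i<2L\}.$$
Each $\alpha\in\Gamma_{Y,i}$ has $\alpha_i\ge L/k\ge2a$. Fix $Y$, choose $\alpha^{(i)}\in\Gamma_{Y,i}$ for each $i$, and form the monomial $m:=\prod_i(u^{(i)})^{\alpha^{(i)}}$. It is divisible by $\Delta^{2a}$. Given $\eta\in K[Z]/\fm_Y^s$, Lemma \ref{interp} provides $h$ of degree at most $a$ that equals $\eta$ modulo $\fm_Y^s$ and lies in $\fm_{Y'}^s$ for every other $Y'\in F^{r\times k}$. The polynomial
$$P:=\tilde h\cdot m/\Delta^{2a}$$
has $i$th degree $\sigma_i(\alpha^{(i)})-a$, so it lies in $\mathcal R'$. Its image $\Lambda(P)$ is $m\otimes\eta$ in the summand $Y$ and zero in the others. By \eqref{same}, the monomials $m$ are linearly independent modulo $\mathcal J_Y$. Consequently
\begin{equation}\label{lower}
\dim\Lambda(\mathcal R')\ge\binom{s+kr-1}{kr}\sum_Y\prod_{i=1}^k|\Gamma_{Y,i}|.
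\end{equation}

Combine \eqref{upper} and \eqref{lower}, and divide by $\prod_iM_i^n$. This gives
$$
\frac1{(kr)!}\sum_Y\prod_{i=1}^k\Big(\frac s{M_i}\Big)^r\frac{|\Gamma_{Y,i}|}{M_i^k}\le\prod_{i=1}^k\frac{|\St(I(M_i))\cap\{L/2\le\sigma_i<2L\}|}{M_i^n}.
$$
As $L\to\infty$ we have $s/M_i\to\tau_i/(2k\kappa)$, and \eqref{shape} yields the proposition.
\end{proof}

This finishes the proof of Theorem \ref{plane-thm}.

\section{The general case}\label{gen-sec}

Let $W\subset\P^N$ have pure dimension $n-1$ and degree $d$, and put $S:=\P^N(F)\setminus W$. We may assume that $S$ is nonempty and that $f\ge0$. For curves there is only one scale, and we can count directly on $W$. We treat this case first.

\begin{proof}[Proof of Theorem \ref{curve-thm}]
For each $w\in W(F)$, choose an irreducible curve $\gamma_w$ through $w$, and put
$$\lambda_w:=\frac1{\deg\gamma_w}\sum_{v\in\gamma_w\cap S}f(v).$$
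It suffices to bound $\sum_w\lambda_w^n$. Take the projection $z=(z_0,\ldots,z_n)$ of Lemma \ref{proj}. Let $\fa(M)\subset K[z_0,\ldots,z_n]$ be spanned by the forms vanishing to order $Mf(v)$ at $z(v)$ for all $v\in S$. We estimate the dimension of
$$A:=K[W]/\fa(M)K[W]$$
from both sides.

The module $K[W]$ over $K[z_0,\ldots,z_n]$ is finitely generated, of dimension $n$ and multiplicity $d$. The primes supplied by Lemma \ref{filt} are therefore generated by forms $H_j$ defining components of $z(W)$, with $\sum_j\deg H_j=d$. No $H_j$ has a zero on $z(S)$, so each is a nonzerodivisor modulo $\fa(M)$. In every degree, $\fa(M)$ has codimension at most $\sum_{v\in S}\binom{\lceil Mf(v)\rceil+n-1}{n}$. Lemmas \ref{cut} and \ref{filt} give
\begin{equation}\label{cupper}
\dim A\le\frac{dM^n}{n!}\sum_{v\in S}f(v)^n+O(M^{n-1}).
\end{equation}

For the lower bound, take $c$ from Lemma \ref{interp}. Fix a degree $t$, and set
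$$s_w:=\max\Big(0,\Big\lfloor\frac{\min(t-c,\ M\lambda_w-t)}{\kappa}\Big\rfloor\Big).$$
Let $P\in\fa(M)$ be a form of degree at most $t$, and let $|\beta|<s_w$. The form $(\partial^\beta P)\circ z$ vanishes to order $Mf(v)-|\beta|$ at each $v\in S$. By \eqref{points}, the sum of these orders over $\gamma_w\cap S$ is at least
$$(M\lambda_w-\kappa|\beta|)\deg\gamma_w>t\deg\gamma_w.$$
By B\'ezout's theorem the form vanishes on $\gamma_w$, and hence at $w$. Thus $P$ vanishes to order $s_w$ at $z(w)$, and so does $P\circ z$ at $w$. It follows that the evaluation map
$$K[W]_t\to\bigoplus_{w\in W(F)}\mathcal O_{W,w}/\fm_w^{s_w}$$
factors through $A_t$. It is onto by Lemma \ref{interp}, so \eqref{local} gives $\dim A_t\ge\sum_ws_w^{n-1}/(n-1)!$. Summing over $t$, we find that
\begin{align*}
\liminf_{M\to\infty}\frac{\dim A}{M^n}&\ge\sum_w\frac1{(n-1)!\,\kappa^{n-1}}\int_0^{\lambda_w}\min(\tau,\lambda_w-\tau)^{n-1}\,d\tau\\
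&=\frac1{n!\,(2\kappa)^{n-1}}\sum_w\lambda_w^n.
\end{align*}
Together with \eqref{cupper}, this proves \eqref{sharp}.

For sharpness, let $q\to\infty$, let $W$ be a union of $d$ rational hyperplanes in $\P^n$, and choose $o\in S$. The function $f:=1_{\{o\}}+q^{-1}$ has $\sum_vf(v)^n=2+o(1)$. Lines through $o$ show that $T_{W,1}f\ge1+(q+1-d)/q$ on $W(F)$, which has $(d+o(1))q^{n-1}$ elements. So the ratio of the two sides of \eqref{sharp} tends to $1$.
\end{proof}

Since $2(q+1)\le3q$, Theorem \ref{curve-thm} contains the case $k=1$ of Theorem \ref{gen-thm}. For the rest of this section let $k\ge2$.

We may assume that $q\ge d$. Otherwise, pass to an extension $F'$ with $d\le|F'|<dq$, and extend $f$ by zero. This does not decrease the left-hand side of the theorem. It multiplies the right-hand side by at most $2d^k$, because
$$|\Gr((F')^n,k)|\le4|F'|^{kr}\le4d^{kr}|\Gr(F^n,k)|.$$

Next we choose linear forms $z_1,\ldots,z_n$ over $F$ with no common zero on $W$. Suppose that $j<n$ and $z_1,\ldots,z_j$ have been chosen. The set $W\cap\{z_1=\cdots=z_j=0\}$ has at most $d\le q$ components. The rational linear forms vanishing on any one component form a proper subspace of $F^{N+1}$, and $q$ proper subspaces cannot cover $F^{N+1}$. So we can choose $z_{j+1}$ to lower the dimension of every component. After $n$ steps the set is empty.

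The resulting map $z:W\to\P^{n-1}$ is finite, and it maps each $\pi\in\Gr(W,k)$ isomorphically onto a rational $(k-1)$-plane. The preimage of such a plane is a linear section of $W$ of dimension at most $k-1$, and it has at most $d$ components. Hence
\begin{equation}\label{fibres}
\text{the induced map }\Gr(W,k)\to\Gr(F^n,k)\text{ is at most $d$-to-one.}
\end{equation}

We now construct the systems. Put $g:=f^{1/k}$. By Lemma \ref{proj}, there is a form $H$ of degree $d$ that vanishes on $W$ and at no point of $S$. Fix a representative $\hat v\in K^{N+1}$ of each $v\in S$. Grade $K[z_1,\ldots,z_n,y]$ by $\deg z_j=1$ and $\deg y=d$. Let $\fa(M)$ be the ideal spanned by the homogeneous elements that vanish to order $Mg(v)$ at $(z(\hat v),H(\hat v))$ for all $v\in S$, and put
$$I(M):=\{Q(z,0):Q\in\fa(M)\}\subset K[z_1,\ldots,z_n].$$
Let $\fb(M)\subset K[\P^N]$ be spanned by the forms vanishing to order $Mg(v)$ at all $v\in S$. Let $J_\pi(M)$ be its image in $K[\pi]$. As $\pi$ is disjoint from $S$, the sequence $J_\pi$ is a system in $k$ variables.

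\begin{lemma}\label{two-vol}
The sequence $I$ is a system, and
$$\vol(I)\le d\sum_{v\in S}f(v)^{n/k},\qquad\vol(J_\pi)\ge T_{W,k}f(\pi).$$
\end{lemma}

\begin{proof}
In any one degree $t$, vanishing to an integer order $m$ at $(z(\hat v),H(\hat v))$ imposes at most $\binom{m+n-1}n$ conditions on $Q$. Indeed, if some $z_j(\hat v)\ne0$, then $Q=z_j^tQ(z/z_j,y/z_j^d)$, and it suffices to impose this order of vanishing on a polynomial in $n$ variables. If $z(\hat v)=0$, it suffices to exclude the monomials of degree less than $m$ in $z$. Since $H(\hat v)\ne0$, the element $y$ is a nonzerodivisor modulo $\fa(M)$. Lemma \ref{cut} now gives
$$\dim K[z]/I(M)\le d\sum_{v\in S}\binom{\lceil Mg(v)\rceil+n-1}n.$$
As $\fa(M)^2\subset\fa(2M)$, the assertions about $I$ follow.

Let $\gamma$ be attached to $\pi$, say $\pi=\gamma\cap\{G=0\}$ with $\deg G=e$. Put $A:=K[\gamma]/\fb(M)K[\gamma]$. For large $t$, \eqref{local} gives
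$$\dim A_t=\sum_{v\in\gamma\cap S}\dim\mathcal O_{\gamma,v}/\fm_v^{\lceil Mg(v)\rceil}\ge\frac{M^k}{k!}\sum_{v\in\gamma\cap S}f(v).$$
The module $K[\gamma]/(G)$ is supported on $\pi$, and has dimension $k$ and multiplicity $e\deg\gamma$. By Lemmas \ref{cut} and \ref{filt},
$$
\frac{eM^k}{k!}\sum_{v\in\gamma\cap S}f(v)\le\dim A/GA\le e\deg\gamma\cdot\dim K[\pi]/J_\pi(M)+O(M^{k-1}).
$$
Let $M\to\infty$, and then take the supremum over $\gamma$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{gen-thm}]
By \eqref{fibres}, we can divide $\Gr(W,k)$ into $d$ classes on each of which $z$ is injective. Fix one class $\Omega$, and an $F$-basis $(x,u)$ of the span of $z_1,\ldots,z_n$. If $\pi\in\Omega$ and $z(\pi)=\pi_Y$, then $K[\pi]=K[u]$, and we put $J_Y:=J_\pi$. For all other $Y$, let $J_Y(M)$ be the unit ideal.

It suffices to check \eqref{hyp} when $J_Y=J_\pi$ and $P=Q(z,0)$, with $Q\in\fa(M)$ homogeneous. The form $(\partial_x^\beta Q)(z,H)$ on $\P^N$ vanishes to order $Mg(v)-|\beta|$ at each $v\in S$. Put $t:=\kappa|\beta|+c+d$, with $c$ as in Lemma \ref{interp}. Since $H$ has no zero on $S$, that lemma provides a form $H'$ of degree $t-d$ such that $u_j^t-HH'$ vanishes to order $|\beta|$ on $S$. Then
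$$(u_j^t-HH')\,(\partial_x^\beta Q)(z,H)\in\fb(M).$$
The restriction of this form to $\pi$ is $u_j^t(\partial_x^\beta P)(Yu,u)$. So \eqref{hyp} holds with the constant $c+d$.

Apply Proposition \ref{vol-prop} and Lemma \ref{two-vol}, and average over the basis $(x,u)$. The result is
$$\frac1{|\Gr(F^n,k)|}\sum_{\pi\in\Omega}T_{W,k}f(\pi)^n\le C_k^n\,d^k\,\|f\|_{\ell^{n/k}}^n.$$
Summing over the $d$ classes proves the theorem.
\end{proof}

\section{Variants}\label{var-sec}

\subsection{The full range of exponents}\label{range-sec}
As stated in \cite{eot}, the conjecture asks for
$$\|T_{n,k}f\|_{\ell^s(\Gr(F^n,k))}\le C\,|\Gr(F^n,k)|^{1/s}\|f\|_{\ell^p}$$
when $1\le p\le n/k$ and $s\le(n-k)p/(p-1)$, with $C$ depending on $n$ and $k$. This holds with $C=C_k$. The case $k=n$ is trivial. For $k<n$, fix a translate of each subspace. Summation over these translates is a linear operator, and we give its target the uniform probability measure. It has norm at most $1$ from $\ell^1$ to $L^\infty$, and at most $C_k$ from $\ell^{n/k}$ to $L^n$ by Theorem \ref{plane-thm}. The Riesz--Thorin theorem gives the case $s=(n-k)p/(p-1)$, and H\"older's inequality gives smaller $s$.

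\subsection{Multiplicities of linear sections}
Proposition \ref{vol-prop} also applies to ideals that do not arise from a function on $F^n$. Let $\fa\subset K[z_1,\ldots,z_n]$ be a proper homogeneous ideal containing $z_1^q,\ldots,z_n^q$, and write $e(\cdot)$ for Hilbert--Samuel multiplicity. Then
$$\E_{\pi\in\Gr(F^n,k)}\,e(\fa|_\pi)^n\le C_k^n\,e(\fa)^k.$$
To see this, take $I(M)=\fa^M$ and $J_Y(M)=(\fa|_{\pi_Y})^M$. The ideal $\fa$ contains the $q$th power of every linear form, and $\partial^\beta(\fa^M)\subset\fa^{\max(M-|\beta|,0)}$ by the Leibniz rule. So \eqref{hyp} holds in all rational coordinates, and we may average as before. This inequality has the same form as that of Busemann--Straus \cite{bs} and Grinberg \cite{grinberg} for the volumes of central sections of a convex body.

\appendix

\section{Review of algebraic geometry}

We collect the facts used above; see \cite{fulton}, \cite{hart} for background. The degree of an algebraic set is the sum of the degrees of its components, and $K[X]$ is the homogeneous coordinate ring of $X$. A finitely generated graded module of Krull dimension $m\ge1$ has \emph{multiplicity} $e$ if its Hilbert polynomial has leading term $et^{m-1}/(m-1)!$.

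A linear section of a set of pure dimension and degree $d$ has at most $d$ components \cite[Example 12.3.1]{fulton}. If $X$ has dimension $m$ at $v$, then Noether normalization of the tangent cone gives
\begin{equation}\label{local}
\dim\mathcal O_{X,v}/\fm_v^s\ge\binom{s+m-1}m\ge\frac{s^m}{m!}\qquad(m\ge1,\ s\ge0).
\end{equation}
The forms $b_{ij}:=X_i^qX_j-X_iX_j^q$ have degree $\kappa$, and their common zero set is $\P^N(F)$. An irreducible curve $\gamma$ cannot lie in all the hypersurfaces $\{b_{ij}=0\}$, so B\'ezout's theorem gives
\begin{equation}\label{points}
|\gamma(F)|\le\kappa\deg\gamma.
\end{equation}

To evaluate a form of degree $t$ near rational points, we divide it by $\ell^t$, where $\ell$ is a fixed linear form over $K$ with no rational zero.

\begin{lemma}[Interpolation]\label{interp}
There is an integer $c=c(N,q)\ge0$ such that, whenever $s\ge0$ and $t\ge\kappa s+c$, the evaluation map
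$$K[\P^N]_t\to\bigoplus_{v\in\P^N(F)}\mathcal O_{\P^N,v}/\fm_v^s$$
is onto. In particular, polynomials of degree at most $t$ on $K^N$ take arbitrarily prescribed values modulo $\fm_v^s$ at all $v\in F^N$.
\end{lemma}

\begin{proof}
Choose forms $\chi_v$ of a common degree $c$, with $\chi_v$ nonzero at $v$ and zero at every other rational point. In the chart $X_j=1$ we have $b_{ij}=X_i^q-X_i$, so the $b_{ij}$ generate the maximal ideal at each rational point. For $0\le l<s$, consider the forms of degree $t$ that are products of $\chi_v$, of $l$ of the $b_{ij}$, and of a power of $\ell$. They span $\fm_v^l/\fm_v^{l+1}$, and they vanish to order $l+1$ at the other rational points. The lemma follows by correcting one order at a time.
\end{proof}

\begin{lemma}[Cutting by a form]\label{cut}
Let $A$ be a nonnegatively graded ring with finite-dimensional graded pieces, and let $G\in A_e$ with $e\ge1$. Then
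$$\sum_{t\le T}\dim(A/GA)_t\ge\sum_{T-e<t\le T}\dim A_t,$$
with equality if $G$ is a nonzerodivisor.
\end{lemma}

\begin{proof}
Sum the inequalities $\dim(A/GA)_t\ge\dim A_t-\dim A_{t-e}$, which are equalities for a nonzerodivisor.
\end{proof}

\begin{lemma}[Filtration]\label{filt}
Let $B$ be a finitely generated graded module of dimension $m\ge1$ and multiplicity $e$ over a standard graded polynomial ring $R$. Let $\fb(M)\supset\fb(1)^M$ be homogeneous ideals such that $B/\fb(1)B$ is finite-dimensional. Then
$$\dim B/\fb(M)B\le\sum_j\dim R/(\fp_j+\fb(M))+O(M^{m-1}),$$
where the $\fp_j$ are homogeneous primes, possibly repeated, that are independent of $M$ and contain the annihilator of $B$. The rings $R/\fp_j$ have Krull dimension $m$, and their multiplicities add up to $e$.
\end{lemma}

\begin{proof}
By \cite[Proposition I.7.4]{hart}, $B$ has a finite filtration whose quotients are shifts of rings $R/\fp$, with $\fp$ a homogeneous prime containing the annihilator of $B$. Let the $\fp_j$ be those for which $R/\fp$ has dimension $m$. Their multiplicities add up to $e$, as Hilbert polynomials are additive. By right exactness of the tensor product, $\dim B/\fb(M)B$ is at most the sum of $\dim R/(\fp+\fb(M))$ over all the quotients. A quotient of dimension less than $m$ contributes at most $\dim R/(\fp+\fb(1)^M)$, which is $O(M^{m-1})$ by the Hilbert--Samuel theorem.
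\end{proof}

\begin{lemma}[Projection]\label{proj}
Let $W\subset\P^N$ have pure dimension $n-1$ and degree $d$, and let $S$ be a nonempty finite set disjoint from $W$. There are linear forms $z_0,\ldots,z_n$ over $K$, with no common zero on $W\cup S$, such that $z(S)\cap z(W)=\emptyset$ in $\P^n$. Moreover, some form of degree $d$ vanishes on $W$ and at no point of $S$.
\end{lemma}

\begin{proof}
The lines joining $S$ to $W$ sweep out a closed set of dimension at most $n$. So $n+1$ general linear forms have no common zero on any of these lines, which gives the first assertion. The image $z(W)$ is a hypersurface of degree at most $d$. Pull back its equation, and multiply by a suitable power of a linear form with no zero on $S$.
\end{proof}

\end{document}
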